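\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,dsfont}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\ind}{\mathds 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\opp}{\boldsymbol p}
\newcommand{\nn}{\mathbf n}
\newcommand{\w}{\mathsf w}
\newcommand{\sR}{\mathsf R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fh}{\mathfrak h}
\newcommand{\scE}{\mathscr E}
\newcommand{\scX}{\mathscr X}
\newcommand{\vr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\kF}{k_{\mathrm F}}
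\newcommand{\gH}{\gamma_{\mathrm H}}
\newcommand{\rH}{\varrho_{\mathrm H}}
\newcommand{\rTF}{\varrho_{\mathrm{TF}}}
\newcommand{\lh}{\lvert\ln\hbar\rvert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Widom's Formula for Many-Body Coulomb Systems]{Widom's Formula and Commutator Asymptotics for Ground States of Many-Body Coulomb Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ fermions in $\R^3$ with Coulomb repulsion, in the scaling $\hbar\sim N^{-1/3}$ that describes heavy atoms, molecules and trapped electron gases. We prove that the entanglement entropy of the exact many-body ground state obeys the logarithmically enhanced area law, with the constant given by Widom's formula for the Thomas--Fermi momentum. For an atom of nuclear charge $Z$, the entropy is of order $Z^{2/3}\ln Z$. The formula holds for all states in an energy window which cannot be enlarged in general. We also establish semiclassical commutator estimates and asymptotics for the one-particle density matrix of these states.
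\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the spatial entanglement of the low-energy states of
\begin{equation}\label{eq:HN}
\cH_N=\sum_{i=1}^N\big(-\hbar^2\Delta_{x_i}+U(x_i)\big)+\hbar^3\sum_{i<j}\frac1{|x_i-x_j|},
\end{equation}
acting on $\bigwedge^N\fh$, where $\fh=L^2(\R^3;\CC^q)$ and $q\ge1$ is the number of spin states. We work in the limit
\[
\hbar\to0,\qquad N\hbar^3\to M\in(0,\infty).
\]
A \emph{state} is an operator $\Gamma\ge0$ on $\bigwedge^N\fh$ with trace one. Its one-particle density matrix $\gamma$ satisfies $0\le\gamma\le1$ and $\Tr\gamma=N$. Given $\Omega\subset\R^3$, the Fock space over $\fh$ is the tensor product of the Fock spaces over $L^2(\Omega;\CC^q)$ and $L^2(\Omega^c;\CC^q)$. Tracing out the second factor gives a density operator $\Gamma_\Omega$, and we set
\[
S_\Omega(\Gamma):=-\Tr(\Gamma_\Omega\ln\Gamma_\Omega).
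\]
When $\Gamma$ is pure, this is the \emph{entanglement entropy} between $\Omega$ and its complement. Our goal is to find its leading asymptotics.

\subsection{Widom's formula}

If $\Gamma$ is a Slater determinant, its one-particle density matrix is a projection $P$, and
\begin{equation}\label{eq:slater}
S_\Omega(\Gamma)=\Tr s(\ind_\Omega P\ind_\Omega),\qquad s(t)=-t\ln t-(1-t)\ln(1-t).
\end{equation}
Wolf \cite{Wolf} and Gioev and Klich \cite{GK} found that a Fermi surface makes this quantity exceed the area law by a logarithm. Gioev and Klich identified the constant through a conjecture of Widom \cite{Widom}. For the free gas $P=\ind_{-\hbar^2\Delta<k^2}$ in $\R^3$, their formula reads
\begin{equation}\label{eq:GK}
\Tr s(\ind_\Omega P\ind_\Omega)\sim\frac{q}{24\pi}\,k^2\,|\partial\Omega|\,\frac{\lh}{\hbar^2}.
\end{equation}
Widom's conjecture was proved by Sobolev \cite{Sobolev}, and \eqref{eq:GK} by Leschke, Sobolev and Spitzer \cite{LSS}. For the spectral projections of Schr\"odinger operators with smooth potentials, Deleporte and Lambert \cite{DL} computed the asymptotics of the particle number variance. They also determined the entropy up to a factor $\ln\lh$ and conjectured the full Widom formula. Widom asymptotics for such projections are the subject of the recent preprint \cite{MZ}. All these works deal with non-interacting particles.

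\subsection{Commutator estimates and semiclassical regularity}

The right-hand side of \eqref{eq:slater} is a function of the singular values of $[\ind_\Omega,P]$. It is therefore tied to the semiclassical commutator estimates
\begin{equation}\label{eq:comm}
\hbar^3\Tr\big|[\phi,P]\big|^p\le C\hbar
\end{equation}
for regular functions $\phi$ of the position. Bounds of this type, for position and momentum, are the assumption on the initial data in the derivation of Hartree--Fock dynamics in \cite{BPS}. They were proved for smooth potentials in \cite{FM}. C\'ardenas and Lafleche \cite{CL}, whose work is our starting point, extended them to $C^{1,1/2}$ potentials and to minimizers of the Hartree energy with Coulomb repulsion. They showed that the relevant input is a bound on the number of eigenvalues near the Fermi level. For the harmonic oscillator, the same estimates persist up to temperatures of order $\hbar$ \cite{CLLS}.

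\subsection{Interacting particles}

The leading order of the ground state energy and density of \eqref{eq:HN} is given by Thomas--Fermi theory \cite{LS,FLS}; see \cite{Car} for quantitative results on states. Finer information is available on the energy, for instance in \cite{Bach} for molecules and in \cite{HPR,BNPSS} for the homogeneous gas.

Much less is known about entanglement. It is predicted in the physics literature that interactions do not change the leading term of the entropy of a Fermi liquid in dimension $d\ge2$ \cite{Swingle,DSY}. Thus \eqref{eq:GK} should remain true for correlated ground states. Formula \eqref{eq:slater} is not available for such states. Moreover, the entropy is a nonlinear function of the reduced density matrices of all orders, and it is much smaller than $N$, so it does not follow from the convergence of states. We are not aware of an earlier proof of the asymptotic formula for the ground state of an interacting Hamiltonian in dimension $d\ge2$.

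\subsection{Main results}

We consider external potentials
\begin{equation*}\tag{H1}\label{H1}
U(x)=U_0(x)-\sum_{j=1}^J\frac{z_j}{|x-R_j|},
\end{equation*}
with $z_j>0$ and distinct $R_j\in\R^3$, of one of the following two types.
\begin{itemize}
\item \emph{Trap}: $U_0$ is locally Lipschitz, $U_0(x)\to\infty$ as $|x|\to\infty$, and $J\ge0$.
\item \emph{Molecule}: $U_0=0$ and $J\ge1$.
\end{itemize}
The region satisfies
\begin{equation*}\tag{H2}\label{H2}
\Omega\text{ is a bounded open set with Lipschitz boundary, and }R_j\notin\partial\Omega\text{ for all }j.
\end{equation*}
Let $D(\vr)=\frac12\iint\vr(x)\vr(y)|x-y|^{-1}\dd x\dd y$. The Thomas--Fermi density $\rTF$ is the unique minimizer of
\begin{equation}\label{eq:TF}
\frac35\Big(\frac{6\pi^2}q\Big)^{2/3}\int\vr^{5/3}+\int U\vr+D(\vr)
\end{equation}
among $\vr\ge0$ with $\int\vr=M$ for a trap, and with $\int\vr\le M$ for a molecule. The local Fermi momentum and the excess energy of a state are
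\[
\kF(x):=\big(6\pi^2\rTF(x)/q\big)^{1/3},\qquad\scX(\Gamma):=\Tr(\cH_N\Gamma)-E_N,
\]
where $E_N$ is the bottom of the spectrum of $\cH_N$. We write $\sigma$ for the surface measure on $\partial\Omega$.

\subsubsection{Entanglement entropy}

\begin{thm}[Widom's formula for Coulomb systems]\label{thm:main}
Assume \eqref{H1} and \eqref{H2}. Let $\Gamma=\Gamma_\hbar$ be ground states of $\cH_N$ or, more generally, any states with
\begin{equation}\label{eq:window}
\scX(\Gamma)=o\big(\hbar^{-1}\lh^2\big).
\end{equation}
Then
\[
\lim_{\hbar\to0}\frac{\hbar^2}{\lh}\,S_\Omega(\Gamma)=\frac q{24\pi}\int_{\partial\Omega}\kF^2\dd\sigma .
\]
\end{thm}

The interaction thus enters the leading term only through the Thomas--Fermi density. After the scaling $x\mapsto Z^{-1/3}x$, an atom of nuclear charge $Z$ is described by $Z^{4/3}\cH_N$ with $\hbar=Z^{-1/3}$ and $U=-1/|x|$. This gives the following.

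\begin{cor}[Heavy atoms]
Let $\Psi_Z$ be a ground state of
\[
\sum_{i=1}^Z\Big(-\Delta_{x_i}-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\]
with $q=2$. Let $\varphi_{\mathrm{TF}}=|x|^{-1}-\rTF*|x|^{-1}$ be the Thomas--Fermi potential of the neutral atom of unit charge. For every $R>0$, the entanglement entropy of $\Psi_Z$ for the ball of radius $RZ^{-1/3}$ around the nucleus equals
\[
\Big(\frac19R^2\varphi_{\mathrm{TF}}(R)+o(1)\Big)Z^{2/3}\ln Z\qquad\text{as }Z\to\infty.
\]
\end{cor}

The small $o$ in \eqref{eq:window} cannot be replaced by a large $O$, even for pure states.

\begin{prop}[Optimality of the energy window]\label{prop:opt}
Let $U$ be a trap with $J=0$, and let $\Omega$ satisfy \eqref{H2} and $\int_{\partial\Omega}\kF^2\dd\sigma>0$. For every $A>0$ there is $C_A$ such that, for $\hbar$ small enough, some Slater determinant $\Gamma$ satisfies
\[
\scX(\Gamma)\le C_A\,\hbar^{-1}\lh^2\qquad\text{and}\qquad S_\Omega(\Gamma)\ge A\,\hbar^{-2}\lh .
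\]
\end{prop}

\subsubsection{Commutator estimates}

The same method extends \eqref{eq:comm} from Hartree minimizers to exact ground states, and it gives asymptotics when $\phi$ is a characteristic function.

\begin{thm}[Many-body commutator estimates]\label{thm:comm}
Assume \eqref{H1} and \eqref{H2}, and let $6/5<p<\infty$. Let $\gamma$ be the one-particle density matrix of $\Gamma$. If $\scX(\Gamma)=O(\hbar^{-1})$, then for every $\phi\in C_c^\infty(\R^3)$
\[
\hbar^3\Tr\big|[\phi,\gamma]\big|^p\le C\hbar .
\]
If \eqref{eq:window} holds, then, with $\mathrm B$ the Euler Beta function,
\[
\lim_{\hbar\to0}\frac{\hbar^2}{\lh}\Tr\big|[\ind_\Omega,\gamma]\big|^p=\frac q{4\pi^3}\,\mathrm B\Big(\frac p2,\frac p2\Big)\int_{\partial\Omega}\kF^2\dd\sigma .
\]
\end{thm}

\begin{remark}
Hartree--Fock minimizers satisfy $\scX=O(\hbar^{-1})$ (see Lemma~\ref{lem:energy} and its proof), so both theorems apply to them. For all states with $\scX=O(\hbar^{-1})$, the proof shows that $S_\Omega$ differs from the entropy of the Fermi projection of Hartree theory by $O(\hbar^{-2}\lh^{1/2})$.
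\end{remark}

\begin{remark}
Our results concern the scaling \eqref{eq:HN} and the von Neumann entropy. We do not treat an infinite Fermi liquid at fixed coupling, nor R\'enyi entropies of correlated states.
\end{remark}

\subsection{Strategy of proof}

Let $H$ be the self-consistent Hartree Hamiltonian, shifted by the chemical potential, and let $P=\ind_{H<0}$. The operator
\begin{equation}\label{eq:N}
\cN=P^\perp\gamma P^\perp+P(1-\gamma)P,\qquad P^\perp=1-P,
\end{equation}
counts the particles and holes of $\Gamma$ relative to $P$. The Lieb--Oxford inequality gives $\Tr(|H|\cN)\le\scX(\Gamma)+C\hbar^{-1}$. For a ground state, this is the energy that a Fermi gas has at temperature $T\sim\hbar$. The thermal entropy at that temperature is of order $\hbar^{-3}T\sim\hbar^{-2}$, which is smaller than Widom's term by a logarithm.

Section~\ref{sec:stab} turns this comparison into a proof. We first show that $\Tr s(\ind_\Omega\gamma\ind_\Omega)$ is close to $\Tr s(\ind_\Omega P\ind_\Omega)$. To pass from $\gamma$ to $\Gamma$, we use the relative entropy of a state with respect to its quasi-free counterpart. This is the \emph{nonfreeness} of Gottlieb and Mauser \cite{GM1,GM2}, and it decreases under restriction. We need a local bound on it, because the Fermi level of a neutral molecule may touch the essential spectrum. Both sharp and smooth cutoffs create too much entropy for this purpose. We therefore add a second copy of the system in the state $P$, and rotate one copy into the other outside $\Omega$.

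It remains to compute the entropy of $P$. We claim no novelty for the one-body Widom formula as such. However, the Hartree potential depends on $\hbar$, has Coulomb poles and has limited regularity, so we give a complete proof of the version we need in Sections~\ref{sec:apriori}--\ref{sec:widom}. As in \cite{FM,CL}, commutators are controlled by a local eigenvalue estimate, which we derive from a Morawetz identity \cite{Mor}. The logarithm comes from the points at distance $\hbar\ll r\ll1$ from $\partial\Omega$. At these scales, a differential inequality in the spirit of Mourre \cite{Mou} reduces the problem to a family of one-dimensional models. These are solved by the Mellin transform, as in \cite{LW}. Section~\ref{sec:int} concludes the proofs.

\section{A priori estimates}\label{sec:apriori}

In Sections~\ref{sec:apriori}--\ref{sec:widom} we omit the spin. We let $H=\opp^2+V_\hbar$ be defined by its quadratic form on $L^2(\R^3)$, where $\opp=-i\hbar\nabla$, and we set
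\[
P=\ind_{H<0},\qquad Q=\ind_\Omega,\qquad Q^\perp=1-Q,\qquad\w(x)=1+\sum_j|x-R_j|^{-1}.
\]
We assume that, uniformly in $\hbar$,
\begin{equation*}\tag{H3}\label{H3}
\begin{gathered}
V_\hbar=W_\hbar-\sum_j\frac{z_j}{|x-R_j|},\qquad W_\hbar\ge-C\ \text{ on }\R^3,\\
|W_\hbar|\le C_K\ \text{ and }\ |\nabla W_\hbar|\le C_K\w\ \text{ on each compact set }K .
\end{gathered}
\end{equation*}
A compact set is called \emph{regular} if it contains no $R_j$. All statements are for $\hbar$ small enough, and constants do not depend on $\hbar$. We write $\|\cdot\|$ for the norm of a vector or an operator, and $\|\cdot\|_p$ for the unscaled Schatten norms.

By Hardy's inequality, $\dom H\subset H^2_{\rm loc}$, so $u\mapsto u(x)$ is continuous on $\dom H$. Hence $f(H)\delta_x\in L^2$ is defined by duality whenever $(1+|\lambda|)f(\lambda)$ is bounded on the spectrum. We define the local spectral measure $\nu_x$ by
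\[
\int|f|^2\dd\nu_x=\hbar^3\|f(H)\delta_x\|^2 .
\]
Note that $\|\psi f(H)\|_2^2=\int|\psi(x)|^2\|f(H)\delta_x\|^2\dd x$. We often use the localization formula
\begin{equation}\label{eq:IMS}
\|\opp\psi u\|^2+\int V_\hbar\psi^2|u|^2=\re\langle\psi^2u,Hu\rangle+\hbar^2\int|\nabla\psi|^2|u|^2,
\end{equation}
which holds for $u\in\dom H$ and real bounded Lipschitz functions $\psi$.

\subsection{Pointwise estimates}

\begin{lem}\label{lem:point}
Let $\Lambda\ge1$, let $x\ne R_j$ for all $j$, and set $\ell=\hbar(\Lambda+\w(x))^{-1/2}$. For every Borel set $I\subset(-\infty,\Lambda]$,
\[
\nu_x(I)\le C(\Lambda+\w(x))^{3/2}\,\|\ind_{B(x,\ell)}\ind_I(H)\|^2\le C(\Lambda+\w(x))^{3/2}.
\]
The constant depends on $W_\hbar$ only through its lower bound.
\end{lem}

\begin{proof}
Let $u$ be a unit vector in the range of $\ind_I(H)$. The vectors $u_t=\cos(t\sqrt{\Lambda-H})u$ stay in this range, have norm at most $1$, and solve $(-\partial_t^2+H-\Lambda)u_t=0$. By Kato's inequality, the function $v(\tau,X)=|u_{\ell\tau/\hbar}(x+\ell X)|$ satisfies on $\R^4$
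\[
-\Delta_{\tau,X}v\le c\,v,\qquad c(X)=\ell^2\hbar^{-2}(V_\hbar-\Lambda)_-(x+\ell X).
\]
We claim that $c$ is bounded in $L^{5/2}(\{|X|<1\})$. If $|x-R_j|\ge2\ell$, the pole $R_j$ contributes at most $2z_j$ to $c$. Otherwise $\ell^2\hbar^{-2}\le|x-R_j|\le2\ell$, and it contributes at most $2z_j/|X-X_j|$ for some point $X_j$. The other terms are bounded, which proves the claim.

Since $5/2>4/2$, the local boundedness theorem for subsolutions \cite[Theorem~4.1]{HL} bounds $v(0)$ by the $L^2$ norm of $v$ on the unit ball. Thus
\[
|u(x)|^2\le C\ell^{-3}\sup_t\|\ind_{B(x,\ell)}u_t\|^2\le C\ell^{-3}\|\ind_{B(x,\ell)}\ind_I(H)\|^2 .
\]
The supremum of $\hbar^3|u(x)|^2$ over $u$ is $\nu_x(I)$.
\end{proof}

Let $f$ be bounded and supported in $(-\infty,\Lambda]$, with $\Lambda\in\R$, and let $\psi$ have compact support. We apply \eqref{eq:IMS} to $u=f(H)e_n$ for an orthonormal basis $(e_n)$ and sum over $n$. The sums converge because $\w^{5/2}\in L^1_{\rm loc}$, and we get
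\begin{equation}\label{eq:grad}
\|\opp\psi f(H)\|_2^2\le\int\big((\Lambda-V_\hbar)\psi^2+\hbar^2|\nabla\psi|^2\big)\|f(H)\delta_x\|^2\dd x .
\end{equation}

\subsection{Local eigenvalue estimates}

\begin{lem}\label{lem:LEE}
Let $\hbar\le\eta\le1$.
\begin{enumerate}
\item[(i)] For $x$ in a regular compact set, $\nu_x([-\eta,\eta])\le C\eta$.
\item[(ii)] Suppose that $V_\hbar\to V$ uniformly near a point $x_0\notin\{R_j\}$ with $V(x_0)\ge0$. If $x\to x_0$, $\eta\to0$ and $\hbar/\eta\to0$, then $\nu_x([-\eta,\eta])=o(\eta)$.
\item[(iii)] For every compact set $K$, $\int_K\w(x)\,\nu_x([-\eta,\eta])\dd x\le C\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
For a smooth real function $a$, let $A=\nabla a\cdot\nabla+\frac12\Delta a$. If $v\in H^2$ has compact support, integration by parts gives
\begin{equation}\label{eq:virial}
\re\langle Av,Hv\rangle=\hbar^2\int\nabla\bar v\cdot\nabla^2a\,\nabla v-\frac{\hbar^2}4\int(\Delta^2a)|v|^2-\frac12\int(\nabla a\cdot\nabla V_\hbar)|v|^2 .
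\end{equation}
Take first $a=(\hbar^2+|\cdot-x|^2)^{1/2}$. Then $\nabla^2a\ge0$, $|\nabla a|\le1$ and $-\Delta^2a=15\hbar^4a^{-7}$. Also $0\le\Delta a\le3/a$, so $\|Av\|\le4\|\nabla v\|$ by Hardy's inequality. For $v$ supported in a fixed regular compact set we obtain
\[
\|\ind_{B(x,\hbar)}v\|^2\le C\|\opp v\|\,\|Hv\|+C\hbar\|v\|^2 .
\]
Let $v=\chi u$, where $u$ is a unit vector in the range of $\Pi=\ind_{|H|\le\eta}$, and $0\le\chi\le1$ is a fixed cutoff with regular support, equal to $1$ near $x$. By \eqref{eq:IMS},
\[
\|\opp v\|^2\le\sup_{\supp\chi}(V_\hbar)_-+\eta+C_\chi\hbar^2,\qquad\|Hv\|\le\eta+C_\chi\hbar .
\]
Lemma~\ref{lem:point} with $\Lambda=1$ now gives (i). It also gives (ii), since in that case we may choose $\chi$ so that the supremum is eventually as small as we wish.

For (iii), it remains to treat a neighborhood of a pole, say $R_1=0$. Take $a=|x|^2/2$, and a cutoff $\chi$ supported in a small ball and equal to $1$ near $0$. Let $(u_n)$ be an orthonormal basis of the range of $\Pi$. Set $v_n=\chi u_n$ and $\rho=\sum|u_n|^2=\hbar^{-3}\nu_x([-\eta,\eta])$.

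The operator $(\Pi\chi)(A\chi\Pi)$ is skew-adjoint, and it is trace class by \eqref{eq:grad}. As $H\Pi$ is bounded and self-adjoint, it follows that $\sum\re\langle Av_n,\chi Hu_n\rangle=0$. Hence \eqref{eq:virial} yields
\[
\sum_n\|\opp v_n\|^2-\frac12\int(x\cdot\nabla V_\hbar)\chi^2\rho=\sum_n\re\langle Av_n,[H,\chi]u_n\rangle\le C\hbar^{-3}\eta .
\]
For the last inequality, note that each term is at most $C\int_{\supp\nabla\chi}(|\opp u_n|^2+|u_n|^2)$, and use (i) and \eqref{eq:grad}. On the other hand, \eqref{eq:IMS} and $H\Pi\ge-\Pi$ give $\sum\|\opp v_n\|^2\ge-\int(V_\hbar+1)\chi^2\rho$. Therefore
\[
\int\big(-V_\hbar-\tfrac12x\cdot\nabla V_\hbar-1\big)\chi^2\rho\le C\hbar^{-3}\eta .
\]
By \eqref{H3}, the bracket equals $z_1/(2|x|)+O(1)$. It is larger than $c\,\w$ on the support of $\chi$ if the ball is small enough.
\end{proof}

Combining the two lemmas, we have for all $\eta\ge\hbar$
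\begin{equation}\label{eq:DOS}
\nu_x([-\eta,\eta])\le C(\eta+\eta^{3/2}),\qquad\int_K\w\,\nu_x([-\eta,\eta])\dd x\le C(\eta+\eta^{3/2}).
\end{equation}
The first bound is uniform on regular compact sets, and the second holds for every compact set $K$. In particular, on regular compact sets,
\begin{equation}\label{eq:green}
\hbar^3\|(H-it)^{-1}\delta_x\|^2\le C\big(|t|^{-1}+|t|^{-1/2}\big)\qquad\text{for }|t|\ge\hbar .
\end{equation}

\section{Commutator estimates}

We use Rotfel'd's inequality \cite[Theorem~IV.2.14]{Bhatia}: if $g$ is concave and non-decreasing on $[0,\infty)$ with $g(0)=0$, and $A,B\ge0$ are compact, then
\begin{equation}\label{eq:rot}
\Tr g(A+B)\le\Tr g(A)+\Tr g(B).
\end{equation}

\subsection{Schatten bounds}

\begin{prop}\label{prop:smooth}
Let $1<p\le2$.
\begin{enumerate}
\item[(i)] For every $\phi\in C_c^\infty(\R^3)$, $\|[\phi,P]\|_p^p\le C\hbar^{-2}$.
\item[(ii)] Let $\hbar\le r\le1$, and let $B(x,2r)$ lie in a fixed regular compact set. If $\phi\in C_c^\infty(B(x,r))$ satisfies $|\nabla^j\phi|\le Cr^{-j}$ for $j\le2$, then $\|[\phi,P]\|_p^p\le C(r/\hbar)^2$.
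\end{enumerate}
\end{prop}

\begin{proof}
In case (i), let $r=1$ and let $B$ be a ball containing $\supp\phi$. In case (ii), let $B=B(x,r)$. We may assume that $\phi$ is real, so it suffices to bound $P^\perp\phi P$. Set $\eta=\hbar/r$ and $\mathsf E_t=e^{-t|H|}$. Differentiating $P^\perp\mathsf E_t\phi\mathsf E_tP$ in $t$ gives
\[
P^\perp\phi P=P^\perp\mathsf E_{1/\eta}\,\phi\,\mathsf E_{1/\eta}P+\int_0^{1/\eta}P^\perp\mathsf E_t\,\ind_B[H,\phi]\,\mathsf E_tP\dd t .
\]
We have $[H,\phi]=-2i\hbar\nabla\phi\cdot\opp-\hbar^2\Delta\phi$. By \eqref{eq:DOS}, \eqref{eq:grad} and Lemma~\ref{lem:point}, for $0<t\le1/\eta$,
\[
\|\mathsf E_t\ind_B\|_2^2\le C\eta^{-3}(t^{-1}+t^{-3/2}),\qquad\|[H,\phi]\mathsf E_tP\|_2^2\le C\eta^{-1}(1+t)^{-1}.
\]
Define $m>2$ by $1/p=1/2+1/m$. Any contraction $X$ satisfies $\|X\|_m\le\|X\|_2^{2/m}$. H\"older's inequality then gives
\[
\|P^\perp\phi P\|_p\le C\eta^{-2/p}+C\eta^{1-3/p}\Big(\int_0^1t^{-3/(2m)}\dd t+\int_1^{1/\eta}t^{-1/p}\dd t\Big)\le C\eta^{-2/p}.\qedhere
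\]
\end{proof}

From now on we fix $r_0\in(0,1)$ such that the closed $4r_0$-neighborhood of $\partial\Omega$ is regular.

\begin{prop}\label{prop:sharp}
Let $1<p\le2$ and assume \eqref{H2}. Then $\|Q^\perp PQ\|_p^p\le C\hbar^{-2}\lh$. Moreover, for each fixed compact set $K\subset\Omega$, $\|Q^\perp P\ind_K\|_p^p\le C\hbar^{-2}$.
\end{prop}

\begin{proof}
If $\phi$ is supported in $\Omega$ and equals $1$ on a set $\Omega'$, then
\begin{equation}\label{eq:piece}
Q^\perp P\ind_{\Omega'}=Q^\perp[P,\phi]\ind_{\Omega'}.
\end{equation}
This proves the second claim. For any finite partition $(\Omega_i)$ of $\Omega$, Inequality~\eqref{eq:rot} with $g(u)=u^{p/2}$ gives
\[
\|Q^\perp PQ\|_p^p=\Tr\Big(\sum_iQ^\perp P\ind_{\Omega_i}PQ^\perp\Big)^{p/2}\le\sum_i\|Q^\perp P\ind_{\Omega_i}\|_p^p .
\]
For $r=2^j\hbar\le r_0$ with $j\ge0$, cut the layer $\{x\in\Omega:r<\dist(x,\partial\Omega)\le2r\}$ into $O(r^{-2})$ pieces of diameter at most $r/2$. By \eqref{eq:piece} and Proposition~\ref{prop:smooth}, each of these $O(\lh)$ layers contributes $O(\hbar^{-2})$.

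Cut the layer $\{x\in\Omega:\dist(x,\partial\Omega)\le\hbar\}$ into $O(\hbar^{-2})$ pieces of diameter at most $\hbar/2$. For such a piece, take $\phi$ as in Proposition~\ref{prop:smooth}(ii) with $r=\hbar$, equal to $1$ on the piece and supported in a ball $B$. Then $\|\ind_BP\|_2\le C$ by Lemma~\ref{lem:point}, so
\[
\|P\ind_{\Omega_i}\|_p\le\|P\phi\|_p\le C\|\ind_BP\|_2^2+\|[P,\phi]\|_p\le C .
\]
The rest of $\Omega$ is at distance at least $r_0$ from $\partial\Omega$, and it contributes $O(\hbar^{-2})$.
\end{proof}

\subsection{Off-diagonal decay}

At distance $r$ from the diagonal, the kernel of $P$ is determined by the energies of order $\hbar/r$. To make this precise, let
\[
F_L(\lambda)=\ind_{\lambda<0}-\frac12+\frac1\pi\arctan\frac\lambda L,\qquad\text{so that}\qquad|F_L(\lambda)|\le\frac{CL}{L+|\lambda|}.
\]

\begin{lem}\label{lem:tail}
Let $B(x,r)$ lie in a fixed regular compact set, with $\hbar\le r\le1$. Let $\eta=\hbar/r$ and $1\le L\le1/\eta$. Then
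\[
\hbar^3\big\|\ind_{B(x,r)^c}\big(P-F_L(H/\eta)\big)\delta_x\big\|^2\le C\eta L^{-3},\qquad\hbar^3\|\ind_{B(x,r)^c}P\delta_x\|^2\le C\eta .
\]
\end{lem}

\begin{proof}
Let $|t|\ge\eta$, $\sR=(H-it)^{-1}$ and $G=\sR^*\delta_x$. Let $\phi$ be a cutoff at scale $r$, supported in $B(x,r/2)$ and equal to $1$ near $x$. By \eqref{eq:IMS},
\[
\|[H,\phi]\sR\|\le C\eta(1+|t|)^{1/2}/|t| .
\]
Evaluating $\phi\sR u-\sR\phi u=\sR[H,\phi]\sR u$ at $x$ gives $\|(1-\phi)G\|\le\|[H,\phi]\sR\|\,\|\ind_{\supp\nabla\phi}G\|$. We use this for two nested cutoffs and then apply \eqref{eq:green}. This yields
\begin{equation}\label{eq:CT}
\|\ind_{B(x,r/2)^c}G\|\le C\hbar^{-3/2}\eta^2\big(|t|^{-5/2}+|t|^{-5/4}\big).
\end{equation}
The same bound holds at all points near $x$. By the spectral theorem,
\[
P-F_L(H/\eta)=\frac12-\frac1{2\pi}\int_{L\eta}^\infty\big((H-it)^{-1}+(H+it)^{-1}\big)\dd t
\]
in the strong sense. Apply this to a vector $u$ vanishing on $B(x,r)$. By \eqref{eq:CT}, near $x$ the resulting function is bounded by $C\hbar^{-3/2}\eta^2(L\eta)^{-3/2}\|u\|$. It is continuous, so the first claim follows by duality. The second follows from the case $L=1$ and \eqref{eq:green}.
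\end{proof}

\section{Local Widom's law}\label{sec:widom}

The goal of this section is the following one-body statement.

\begin{prop}\label{prop:widom}
Assume \eqref{H2} and \eqref{H3}, and that $V_\hbar\to V$ uniformly near $\partial\Omega$. Let $f\in C([0,1])$ satisfy $|f(t)|\le C(t(1-t))^\alpha$ for some $\alpha>1/2$. Then
\[
\lim_{\hbar\to0}\frac{\hbar^2}{\lh}\Tr f(QPQ)=\frac1{8\pi^3}\int_{\partial\Omega}V_-\dd\sigma\int_0^1\frac{f(t)}{t(1-t)}\dd t .
\]
\end{prop}

Around a point $x\notin\{R_j\}$, we pass unitarily to the microscopic variable $X=(\cdot-x)/\hbar$. Then $\opp=-i\nabla_X$, and the Dirac mass $\delta$ at $X=0$ satisfies $\|f(H)\delta\|^2=\int|f|^2\dd\nu_x$.

For non-real $z$, the function $G_0=(-\Delta_X+V_\hbar(x)-z)^{-1}\delta$ decays exponentially. If $\chi$ is a fixed cutoff in the original variable, with regular support and equal to $1$ near $x$, then $(H-z)\chi G_0=\delta+O_{L^2}(\hbar)$. Hence, locally uniformly in $z\in\CC\setminus\R$,
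\begin{equation}\label{eq:frozen}
\|(H-z)^{-1}\delta-G_0\|\le C_z\hbar .
\end{equation}

\subsection{The Green function near the Fermi level}

Until the end of Section~\ref{sec:model}, we consider a sequence along which
\begin{equation}\label{eq:regime}
\hbar\to0,\qquad r\to0,\qquad\eta:=\hbar/r\to0,\qquad x\to x_0\notin\{R_j\},\qquad k_\hbar^2:=-V_\hbar(x)\to k^2>0 .
\end{equation}
Fix a cutoff $\chi$ with regular support, equal to $1$ near $x_0$, and let
\[
H'=\opp^2-k_\hbar^2+\widetilde W,\qquad\widetilde W=\chi\,(V_\hbar-V_\hbar(x)).
\]
This family satisfies \eqref{H3} without poles, so \eqref{eq:green} and \eqref{eq:frozen} apply to it. In the variable $X$, the potential $\widetilde W$ is bounded and compactly supported, and $\widetilde W(0)=0$ and $|\nabla\widetilde W|\le C\hbar$. In particular, for $b\in C_c^\infty(\R^3)$, the Schur test gives
\begin{equation}\label{eq:bH}
\|[H',b(\opp)]\|\le C\hbar .
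\end{equation}
We set $\kappa=k/(16\pi^3)$.

\begin{lem}\label{lem:local}
For real $b\in C_c^\infty(\R^3)$ there is a constant $c_b$ such that, for all $z_0$ with $\pm\im z_0>0$,
\[
\big\langle b(\opp)\delta,(H'-\eta z_0)^{-1}\delta\big\rangle\to c_b\pm i\pi\kappa\int_{\Sp}b(k\omega)\dd\omega .
\]
\end{lem}

\begin{proof}
Let $z=\eta\re z_0\pm it$ with $\eta|\im z_0|\le t\le1$. Write $\zeta=k_\hbar^2+z$, $\sR=(H'-z)^{-1}$ and $G=\sR\delta$. Let $\beta=b(\opp)\delta$, which is a fixed Schwartz function, and let $\Theta(z)=\langle\beta,G\rangle$.

Since $G=G_0-(-\Delta-\zeta)^{-1}\widetilde WG$, both $|X|G$ and $X\cdot\nabla G$ belong to $L^2$. Applying $X_j$ and $X\cdot\nabla$ to the equation $(H'-z)G=\delta$ gives
\begin{equation}\label{eq:XG}
X_jG=-2i\,\sR\,\opp_jG,\qquad X\cdot\nabla G+G=2\zeta\,\sR G-\sR\,(2\widetilde W+X\cdot\nabla\widetilde W)G .
\end{equation}
By \eqref{eq:green}, $\|G\|\le Ct^{-1/2}$. As $\|\sR\opp_j\|\le C/t$, the first identity gives $\||X|G\|\le Ct^{-3/2}$. By \eqref{eq:bH},
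\[
\|\sR^*\beta\|\le C(1+\hbar/t)\|\sR^*\delta\|\le Ct^{-1/2}.
\]
We pair the second identity in \eqref{eq:XG} with $\beta$ and integrate by parts on the left-hand side. Since $\Theta'(z)=\langle\beta,\sR G\rangle$, $|\zeta|\ge k^2/2$ and $|2\widetilde W+X\cdot\nabla\widetilde W|\le C\hbar|X|$, we get
\[
|\Theta'(z)|\le C\big(t^{-1/2}+\hbar t^{-2}\big).
\]
For fixed $t_0\in(0,1)$, integration in $t$ yields $|\Theta(\eta z_0)-\Theta(\eta\re z_0\pm it_0)|\le C(\sqrt{t_0}+r)$. By \eqref{eq:frozen},
\[
\Theta(\eta\re z_0\pm it_0)\to\frac1{(2\pi)^3}\int\frac{b(\xi)}{|\xi|^2-k^2\mp it_0}\dd\xi .
\]
We conclude by letting $t_0\to0$ with Plemelj's formula.
\end{proof}

\subsection{The limit model}\label{sec:model}

We introduce the mesoscopic objects
\[
y=\eta X=(\cdot-x)/r,\qquad\widetilde H=H/\eta,\qquad\tilde\delta=\eta^{-1/2}\delta .
\]
Fix a free ultrafilter on the index set of the sequence. Let $\mathfrak H$ be the ultraproduct Hilbert space, which consists of the bounded sequences in $L^2(\R^3)$, modulo those tending to $0$ along the ultrafilter. A bounded sequence of vectors $v$ defines $\{v\}\in\mathfrak H$, and a bounded sequence of operators $A$ defines an operator $\{A\}$ on $\mathfrak H$. The map $A\mapsto\{A\}$ is a $*$-homomorphism. A bounded numerical sequence converges as soon as its limit is the same along all free ultrafilters.

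Let $\mathfrak K=L^2(\R\times\Sp,\kappa\dd\lambda\dd\omega)$. For a unit vector $\nn$, let $Y=2ik(\omega\cdot\nn)\partial_\lambda$, which is self-adjoint on $\mathfrak K$.

\begin{lem}\label{lem:model}
There is an isometry $\cJ:\mathfrak K\to\mathfrak H$ with the following properties, for every bounded function $f$ on $\R$ with finitely many discontinuities.
\begin{enumerate}
\item[(i)] $\{f(\widetilde H)\}\cJ=\cJ f(\lambda)$ and $\{f(y\cdot\nn)\}\cJ=\cJ f(Y)$.
\item[(ii)] If $\lambda f(\lambda)$ is bounded, then $\{f(\widetilde H)\tilde\delta\}=\cJ f$.
\item[(iii)] $\{\ind_{|y|>L}\}\cJ\to0$ strongly as $L\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: construction.} For non-real $z$, let $\sR_z=(H'/\eta-z)^{-1}$ and $v_z=\sR_z\tilde\delta$. The vectors $v_z$ are bounded by \eqref{eq:green}, and the operators $\sR_z\opp_j$ are bounded uniformly in $\hbar$. By \eqref{eq:bH}, $\|[H'/\eta,b(\opp)]\|\le Cr$. For real $b\in C_c^\infty$ and $\bar z\ne z'$, the resolvent identity and Lemma~\ref{lem:local} give
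\[
\langle v_z,b(\opp)v_{z'}\rangle=\frac{\langle b(\opp)\tilde\delta,(\sR_{\bar z}-\sR_{z'})\tilde\delta\rangle}{\bar z-z'}+O(r)\to\kappa\int_{\Sp}b(k\omega)\dd\omega\int_\R\frac{\dd\lambda}{(\lambda-\bar z)(\lambda-z')}.
\]
The case $\bar z=z'$ follows, because $v_z$ is locally Lipschitz in $z$, uniformly in $\hbar$. Hence
\[
\cJ\big(b(k\omega)(\lambda-z)^{-1}\big):=\{b(\opp)v_z\}
\]
defines an isometry on the span $\mathcal D$ of these functions. This span is dense in $L^2(\Sp;H^1(\R))$, so it is dense in $\mathfrak K$ and it is a core for $Y$. Since $\{\sR_z\}$ commutes with $\{b(\opp)\}$, the resolvent identity gives $\{\sR_z\}\cJ=\cJ(\lambda-z)^{-1}$.

\emph{Step 2: the position.} By \eqref{eq:XG}, $y_jv_z=-2i\sR_z\opp_jv_z$, which is bounded. We also have $\|[y_j,b(\opp)]\|\le C\eta$ and $\|[b(\opp),\sR_z]\opp_j\|\le Cr$. Thus $y_jb(\opp)v_z$ is bounded, which proves (iii), and
\[
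\{(y\cdot\nn)\,b(\opp)v_z\}=-2i\{\sR_z(\opp\cdot\nn)b(\opp)v_z\}=\cJ Y\big(b(k\omega)(\lambda-z)^{-1}\big).
\]
As $\mathcal D$ is a core, it follows that $\{(y\cdot\nn-z)^{-1}\}\cJ=\cJ(Y-z)^{-1}$.

\emph{Step 3: the initial vector.} We have
\[
(\opp^2-k^2)v_z=\eta^{1/2}\delta+(\eta z+k_\hbar^2-k^2-\widetilde W)v_z .
\]
The last term tends to $0$ in $L^2$, because $|\widetilde W|\le Cr|y|$. If $b=1$ near the sphere $|\xi|=k$, then $(1-b(\xi))/(|\xi|^2-k^2)$ belongs to $L^2\cap L^\infty$. Therefore $(1-b(\opp))v_z\to0$, that is, $\{v_z\}=\cJ(\lambda-z)^{-1}$.

\emph{Step 4: from $H'$ to $H$.} Let $\chi_1$ be a fixed cutoff in the original variable, equal to $1$ near $x_0$ and supported where $\chi=1$. By (iii), $\{\chi_1\}\cJ=\cJ$. Moreover,
\[
\chi_1\sR_z-(\widetilde H-z)^{-1}\chi_1=(\widetilde H-z)^{-1}[\widetilde H,\chi_1]\,\sR_z,
\]
and $\|(\widetilde H-z)^{-1}[\widetilde H,\chi_1]\|\le Cr$ by \eqref{eq:IMS}. Applying this identity to the range of $\cJ$ and to $\tilde\delta$, we find
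\[
\{(\widetilde H-z)^{-1}\}\cJ=\cJ(\lambda-z)^{-1},\qquad\{(\widetilde H-i)^{-1}\tilde\delta\}=\cJ(\lambda-i)^{-1}.
\]

\emph{Step 5: functional calculus.} By the Stone--Weierstrass theorem, (i) holds for $f\in C_0(\R)$. For general $f$, write $f=f\vartheta+f(1-\vartheta)$, where $\vartheta\in C_c(\R;[0,1])$ vanishes near the discontinuities of $f$. For $u\in\mathfrak K$,
\[
\|\{(f(1-\vartheta))(\widetilde H)\}\cJ u\|\le\|f\|_{L^\infty}\|(1-\vartheta(\lambda))u\|,
\]
and likewise for $y\cdot\nn$ and $Y$. Neither $\lambda$ nor $Y$ has eigenvalues, so these terms vanish as $\vartheta$ increases to $1$ off the discontinuities. This proves (i). Applying (i) to $f(\lambda)(\lambda-i)$ gives (ii).
\end{proof}

In particular, under \eqref{eq:regime} and for every bounded interval $I$,
\begin{equation}\label{eq:LDOS}
\eta^{-1}\nu_x(\eta I)\to\frac k{4\pi^2}|I| .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:widom}}

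For $x\in\Omega$, set $u_x=Q^\perp P\delta_x$, in the original variables. In suitable orthonormal coordinates, $\Omega$ is locally of the form $\{x_3<\mathsf f(x')\}$ with $\mathsf f$ Lipschitz.

\begin{lem}\label{lem:pointwise}
Let $x_0=(x',\mathsf f(x'))$ be a point where $\mathsf f$ is differentiable, with outer unit normal $\nn=(n_1,n_2,n_3)$. Let $x=x_0-re_3$, where $r\to0$ and $\eta=\hbar/r\to0$. Then for every $\varphi\in C([0,1])$,
\[
\hbar^2r\,\big\langle u_x,\varphi(Q^\perp P^\perp Q^\perp)u_x\big\rangle\to\frac{V_-(x_0)}{8\pi^3n_3}\int_0^1\varphi .
\]
\end{lem}

\begin{proof}
In the microscopic variable, the left-hand side is $\langle\tilde u,\varphi(Q^\perp P^\perp Q^\perp)\tilde u\rangle$ with $\tilde u=Q^\perp P\tilde\delta$. Since $B(x,cr)\subset\Omega$ for some $c>0$, Lemma~\ref{lem:tail} shows that for fixed large $L$,
\begin{equation}\label{eq:approx}
\limsup\|\tilde u-Q^\perp F_L(\widetilde H)\tilde\delta\|\le CL^{-3/2}.
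\end{equation}
Suppose first that $V(x_0)\ge0$. In $\|F_L(\widetilde H)\tilde\delta\|^2=\eta^{-1}\int F_L(\lambda/\eta)^2\dd\nu_x$, the region $|\lambda|\le\Lambda\eta$ contributes $o(1)$ by Lemma~\ref{lem:LEE}(ii). The rest contributes at most $CL^2/\Lambda$ by \eqref{eq:DOS}. Hence $\tilde u\to0$, as claimed.

Suppose now that $V(x_0)=-k^2<0$. By differentiability, for all $\eps,L'>0$ we eventually have
\[
|Q^\perp-\ind_{y\cdot\nn>n_3}|\le\ind_{|y\cdot\nn-n_3|\le\eps}+\ind_{|y|>L'}.
\]
Lemma~\ref{lem:model} therefore gives
\[
\{Q^\perp\}\cJ=\cJ\ind_{Y>n_3},\qquad\{P^\perp\}\cJ=\cJ\ind_{\lambda>0},\qquad\{F_L(\widetilde H)\tilde\delta\}=\cJ F_L .
\]
The model operators act separately for each $\omega$. We apply the Fourier transform $u\mapsto(2\pi)^{-1/2}\int e^{i\lambda t}u(\lambda)\dd\lambda$. Then $Y$ becomes the multiplication by $2k(\omega\cdot\nn)t$, and $\ind_{\lambda>0}$ becomes the Hardy projection, with kernel
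\[
\frac12\delta(t-t')+\frac i{2\pi}\,\mathrm{p.v.}\,\frac1{t-t'}.
\]
The function $F_L$ becomes $(1-e^{-L|t|})/(\sqrt{2\pi}\,it)$.

Let $\tau=n_3/(2k|\omega\cdot\nn|)$, and assume that $\omega\cdot\nn>0$, so that $\ind_{Y>n_3}=\ind_{t>\tau}$. Letting $L\to\infty$ in \eqref{eq:approx}, we see that $\{\tilde u\}$ is the image under $\cJ$ of a vector whose component at $\omega$ is $\ind_{t>\tau}/(\sqrt{2\pi}\,it)$.

The compression of the Hardy projection to $L^2(\tau,\infty)$ is diagonalized by the Mellin transform. Indeed, $\mathrm{p.v.}\int_0^\infty t^{a-1}(1-t)^{-1}\dd t=\pi\cot(\pi a)$ for $0<\re a<1$. So the generalized eigenfunctions are $(2\pi)^{-1/2}(t-\tau)^{-1/2+i\varsigma}$, $\varsigma\in\R$, with eigenvalues $\frac12(1+\tanh\pi\varsigma)$. The Mellin transform of our vector has squared modulus
\[
\Big|\frac1{2\pi}\int_0^\infty\frac{t^{-1/2-i\varsigma}}{t+\tau}\dd t\Big|^2=\frac1{4\tau\cosh^2\pi\varsigma}.
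\]
Its spectral measure is thus $(2\pi\tau)^{-1}$ times the Lebesgue measure on $[0,1]$. If $\omega\cdot\nn<0$, the reflection $t\mapsto-t$ exchanges the Hardy projection with its complement, and we get the same measure. The limit along any ultrafilter is therefore
\[
\kappa\int_{\Sp}\frac{k\,|\omega\cdot\nn|}{\pi n_3}\dd\omega\int_0^1\varphi=\frac{k^2}{8\pi^3n_3}\int_0^1\varphi .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:widom}]
Assume first that $f(t)=t(1-t)\varphi(t)$ with $\varphi$ continuous. The Hilbert--Schmidt operator $\mathsf C=Q^\perp PQ$ satisfies
\[
\mathsf C^*\mathsf C=QPQ-(QPQ)^2,\qquad\mathsf C\,QPQ=Q^\perp P^\perp Q^\perp\,\mathsf C .
\]
Hence
\[
\Tr f(QPQ)=\Tr\big(\mathsf C^*\varphi(Q^\perp P^\perp Q^\perp)\mathsf C\big)=\int_\Omega\big\langle u_x,\varphi(Q^\perp P^\perp Q^\perp)u_x\big\rangle\dd x .
\]
By Proposition~\ref{prop:sharp}, a fixed compact subset of $\Omega$ contributes $O(\hbar^{-2})$. Near $\partial\Omega$ we use a partition of unity, and in each chart we write $x=(x',\mathsf f(x')-r)$. Lemmas~\ref{lem:point} and~\ref{lem:tail} give
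\[
\|u_x\|^2\le\frac C{\hbar^2(r+\hbar)}.
\]
So the region $r\le\hbar$ contributes $O(\hbar^{-2})$. In the remaining region we set $r=\hbar^\theta$ with $\theta\in(0,1)$, so that $\mathrm dx=\lh\,r\dd\theta\dd x'$. By Rademacher's theorem, Lemma~\ref{lem:pointwise} applies for almost every $(x',\theta)$. Since $\mathrm dx'/n_3=\mathrm d\sigma$, dominated convergence gives the result.

For general $f$, choose $1<p<\min(2,2\alpha)$. Write $f=f_1+f_2$, where $f_1\in C_c((0,1))$ and $|f_2(t)|\le\eps(t(1-t))^{p/2}$. Proposition~\ref{prop:sharp} gives $|\Tr f_2(QPQ)|\le C\eps\hbar^{-2}\lh$, and we let $\eps\to0$.
\end{proof}

\section{Stability of the entanglement entropy}\label{sec:stab}

We now restore the spin. The operator $H$ acts on $\fh$ as the identity in the spin variable, which multiplies the previous traces by $q$. We assume \eqref{H2} and \eqref{H3}, and that $P$ has finite rank. The main result of this section compares an arbitrary many-body state with the Fermi sea.

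\begin{thm}\label{thm:stab}
Let $\Gamma$ be an $N$-particle state, and let $\cN$ be defined by \eqref{eq:N}. If
\begin{equation}\label{eq:T}
\Tr(|H|\cN)\le\hbar^{-3}T^2\qquad\text{for some }T\in[\hbar,1],
\end{equation}
then
\[
\big|S_\Omega(\Gamma)-\Tr s(QPQ)\big|\le C\hbar^{-2}\Big(\frac T\hbar+\sqrt{\frac T\hbar\,\lh}\,\Big).
\]
\end{thm}

\subsection{The excitations}

Being block diagonal, $\cN$ satisfies $0\le\cN\le1$. Expanding its definition gives
\begin{equation}\label{eq:Nid}
\cN=\gamma-\gamma^2+(\gamma-P)^2 .
\end{equation}

\begin{lem}\label{lem:exc}
Assume \eqref{eq:T}. For real $\chi\in C_c^\infty(\R^3)$ and $6/5<p<\infty$, we have $\|\cN^{1/2}\chi\|_p^p\le C\hbar^{-3}T$.
\end{lem}

\begin{proof}
Since $\cN^{1/2}\chi$ is bounded, we may assume that $p<2$. Define $m$ by $1/p=1/2+1/m$, so that $m>3$. Decompose $|H|$ dyadically at the energies $\eta=2^jT$, $j\ge0$. By \eqref{eq:DOS},
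\begin{equation}\label{eq:res}
\|(|H|+T)^{-1/2}\chi\|_m\le C\sum_\eta\eta^{-1/2}\big(\hbar^{-3}(\eta+\eta^{3/2})\big)^{1/m}\le CT^{-1/2}(\hbar^{-3}T)^{1/m}.
\end{equation}
Let $\Pi=\ind_{|H|\le T}$. H\"older's inequality, \eqref{eq:T} and \eqref{eq:res} give
\[
\|\cN^{1/2}(1-\Pi)\chi\|_p\le\sqrt2\,\|\cN^{1/2}|H|^{1/2}\|_2\,\|(|H|+T)^{-1/2}\chi\|_m\le C(\hbar^{-3}T)^{1/p}.
\]
For the low energies, take $\chi_1\in C_c^\infty$ equal to $1$ on $\supp\chi$, and write
\[
\chi\Pi=\chi_1(H-iT)^{-1}\,(H-iT)\chi\Pi .
\]
By \eqref{eq:res}, $\|\chi_1(H-iT)^{-1}\|_m\le CT^{-1}(\hbar^{-3}T)^{1/m}$. By \eqref{eq:grad} and \eqref{eq:DOS},
\[
\|(H-iT)\chi\Pi\|_2\le2T\|\chi\Pi\|_2+\|[H,\chi]\Pi\|_2\le C(T+\hbar)(\hbar^{-3}T)^{1/2}.
\]
Hence $\|\cN^{1/2}\Pi\chi\|_p\le\|\chi\Pi\|_p\le C(\hbar^{-3}T)^{1/p}$.
\end{proof}

\subsection{The quasi-free entropy}

The next lemma holds on any Hilbert space.

\begin{lem}\label{lem:qf}
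Let $0\le\gamma\le1$ be trace class, let $P$ be a projection of finite rank, and let $\cN$ be given by \eqref{eq:N}. For every projection $\Pi$, every $0<\eps\le1$ and every $1<p<2$,
\begin{align*}
\Tr s(\Pi P\Pi)&\le C_p\|\Pi^\perp P\Pi\|_p^p,\\
\big|\Tr s(\Pi\gamma\Pi)-\Tr s(\Pi P\Pi)\big|&\le\eps\Tr s(\Pi P\Pi)+C_p\,\eps^{-1}\|\cN^{1/2}\Pi\|_p^p .
\end{align*}
\end{lem}

\begin{proof}
We have $s(t)=g(t(1-t))$, where
\[
g(u)=\ln2-\sum_{n\ge1}\frac{(1-4u)^n}{2n(2n-1)}\qquad\text{for }0\le u\le\tfrac14 .
\]
Extend $g$ by $\ln2$ for $u\ge1/4$. Then $g$ is concave and non-decreasing with $g(0)=0$. In particular, $g(cu)\le cg(u)$ for $c\ge1$. Also $g(u)\le C_pu^{p/2}$. Set
\[
A_\gamma=\Pi\gamma\Pi-(\Pi\gamma\Pi)^2=\Pi(\gamma-\gamma^2)\Pi+|\Pi^\perp\gamma\Pi|^2,\qquad A_P=|\Pi^\perp P\Pi|^2 .
\]
Then $\Tr s(\Pi\gamma\Pi)=\Tr g(A_\gamma)$ and $\Tr s(\Pi P\Pi)=\Tr g(A_P)$, which gives the first claim. The operator inequality $|X+X'|^2\le(1+\eps)|X|^2+(1+\eps^{-1})|X'|^2$ and \eqref{eq:Nid} imply
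\[
A_\gamma\le(1+\eps)A_P+(1+\eps^{-1})\Pi\cN\Pi,\qquad A_P\le(1+\eps)A_\gamma+(1+\eps^{-1})\Pi\cN\Pi .
\]
The functional $\Tr g$ is monotone by the min-max principle, and subadditive by \eqref{eq:rot}. Applying it to these two inequalities gives the second claim.
\end{proof}

\subsection{The many-body entropy}

Let $\Gamma$ be a density operator on a fermionic Fock space, with von Neumann entropy $S(\Gamma)$ and trace-class one-particle density matrix $\gamma$. Its nonfreeness is its relative entropy with respect to the gauge-invariant quasi-free state with the same $\gamma$. We use two facts from \cite{GM1,GM2}.
\begin{itemize}
\item If $\Tr s(\gamma)<\infty$, the nonfreeness equals $\Tr s(\gamma)-S(\Gamma)\ge0$.
\item The nonfreeness does not increase when $\Gamma$ is restricted to the Fock space over a closed subspace. This is the monotonicity of the relative entropy.
\end{itemize}
Let $\Pi_1\le\Pi_2$ be projections, and let $\Gamma_1$ be the restriction of $\Gamma$ to the range of $\Pi_1$. Applying these facts to the restriction of $\Gamma$ to the range of $\Pi_2$, we obtain
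\begin{equation}\label{eq:nonfree}
0\le\Tr s(\Pi_1\gamma\Pi_1)-S(\Gamma_1)\le\Tr s(\Pi_2\gamma\Pi_2)
\end{equation}
whenever both traces are finite.

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Fix $p=3/2$. Choose a smooth function $\theta:\R^3\to[0,\pi/2]$ which vanishes on $\Omega$ and equals $\pi/2$ outside a compact set. Then $\chi=\cos\theta$ belongs to $C_c^\infty$ and equals $1$ on $\Omega$.

By Lemma~\ref{lem:qf} and Proposition~\ref{prop:sharp}, $\Tr s(QPQ)\le C\hbar^{-2}\lh$. Lemmas~\ref{lem:qf} and~\ref{lem:exc} then give
\begin{equation}\label{eq:step1}
\big|\Tr s(Q\gamma Q)-\Tr s(QPQ)\big|\le C\eps\hbar^{-2}\lh+C\eps^{-1}\hbar^{-3}T .
\end{equation}

We now double the one-particle space. Let $\Gamma_P$ be the Slater determinant associated with $P$, and consider $\widehat\Gamma=\Gamma\otimes\Gamma_P$ on the Fock space over $\fh\oplus\fh$. Each factor has a fixed number of particles, so the one-particle density matrix of $\widehat\Gamma$ is $\widehat\gamma=\gamma\oplus P$. Set $\widehat P=P\oplus P$ and
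\[
\Pi_1=\begin{pmatrix}Q&0\\0&0\end{pmatrix},\qquad\Pi_2=\begin{pmatrix}\cos^2\theta&\cos\theta\sin\theta\\\cos\theta\sin\theta&\sin^2\theta\end{pmatrix}.
\]
These are projections with $\Pi_1\le\Pi_2$, and the restriction of $\widehat\Gamma$ to the range of $\Pi_1$ is $\Gamma_\Omega$.

Up to constants, the entries of $\Pi_2$ belong to $C_c^\infty$. So Proposition~\ref{prop:smooth}(i) gives $\|[\Pi_2,\widehat P]\|_p^p\le C\hbar^{-2}$. The operator \eqref{eq:N} for the pair $(\widehat\gamma,\widehat P)$ is $\cN\oplus0$, and
\[
\|(\cN^{1/2}\oplus0)\Pi_2\|_p=\|\cN^{1/2}\chi\|_p .
\]
Lemma~\ref{lem:qf} with $\eps=1$ and Lemma~\ref{lem:exc} yield
\[
\Tr s(\Pi_2\widehat\gamma\,\Pi_2)\le C\hbar^{-2}+C\hbar^{-3}T\le C\hbar^{-3}T .
\]
By \eqref{eq:nonfree}, we conclude that
\[
0\le\Tr s(Q\gamma Q)-S_\Omega(\Gamma)\le C\hbar^{-3}T .
\]
It remains to combine this with \eqref{eq:step1} for $\eps^2=\min\big(1,T/(\hbar\lh)\big)$.
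\end{proof}

\section{Interacting case: Coulomb systems}\label{sec:int}

For $0\le\gamma\le1$ on $\fh$, let $\vr_\gamma(x)=\hbar^3\Tr_{\CC^q}\gamma(x,x)$. The Hartree energy is
\[
\scE(\gamma)=\Tr\big((\opp^2+U)\gamma\big)+\hbar^{-3}D(\vr_\gamma).
\]
Let $\gH$ minimize it under the constraint $\Tr\gamma=N$ for a trap, and $\Tr\gamma\le N$ for a molecule. We write $\rH$ for its density. A minimizer exists by the direct method, and by convexity it also minimizes the linearized energy; see for instance \cite{Sol,Ng}. Hence there is $\mu_\hbar\in\R$ such that
\begin{equation}\label{eq:EL}
\ind_{H<0}\le\gH\le\ind_{H\le0},\qquad H=\opp^2+V_\hbar,\qquad V_\hbar=U+\rH*|x|^{-1}-\mu_\hbar .
\end{equation}
For a molecule, moreover, $\mu_\hbar\le0$ and $\mu_\hbar(N-\Tr\gH)=0$. In both cases $P=\ind_{H<0}$ has rank at most $N$.

\subsection{A priori estimates}

We use the Lieb--Thirring inequality $\hbar^3\Tr(\opp^2\gamma)\ge c\int\vr_\gamma^{5/3}$ and the Cwikel--Lieb--Rozenblum bound; see \cite{LSei}. Since $U_-\in L^{5/2}+L^\infty$, the first one shows that, for $\Tr\gamma\le N$,
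\begin{equation}\label{eq:LT}
\hbar^3\Tr\big((\opp^2+U)\gamma\big)\le C\quad\Longrightarrow\quad\int\vr_\gamma^{5/3}+\int U_+\vr_\gamma\le C' .
\end{equation}
The first $N$ Dirichlet eigenfunctions of a unit cube give a trial state with energy $O(\hbar^{-3})$. So $\scE(\gH)\le C\hbar^{-3}$, and \eqref{eq:LT} applies to $\gH$.

\begin{lem}\label{lem:hartree}
The potentials $V_\hbar$ satisfy \eqref{H3}. They converge uniformly on regular compact sets to a function $V$ with $V_-=\kF^2$.
\end{lem}

\begin{proof}
\emph{Bounds.} By \eqref{eq:LT}, $\Phi_\hbar=\rH*|x|^{-1}$ satisfies $0\le\Phi_\hbar\le C$. For a trap, the min-max principle with Dirichlet eigenfunctions of a cube bounds the $(N+1)$-th eigenvalue of $H+\mu_\hbar$ by a constant. Thus $\mu_\hbar\le C$ in both cases. If $\mu_\hbar<0$, then
\[
N=\Tr\gH\le C\hbar^{-3}\int(U-\mu_\hbar-1)_-^{3/2}.
\]
The integral tends to $0$ as $\mu_\hbar\to-\infty$, so $\mu_\hbar\ge-C$.

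Consequently, $W_\hbar=U_0+\Phi_\hbar-\mu_\hbar$ is bounded from below and locally bounded, uniformly in $\hbar$. The proof of Lemma~\ref{lem:point} uses nothing more, and it gives $\rH\le C\w^{3/2}$. Together with $\int\rH\le C$, this implies $|\nabla\Phi_\hbar|\le\rH*|x|^{-2}\le C\w^{1/2}$. This proves \eqref{H3}.

\emph{Convergence.} Along a subsequence, $\mu_\hbar\to\mu$ and $V_\hbar\to V$ uniformly on regular compact sets. Fix $x\notin\{R_j\}$, and define $\nu_x^0$ by
\[
\nu^0_x((-\infty,\lambda])=\frac1{6\pi^2}(\lambda-V(x))_+^{3/2}.
\]
By \eqref{eq:frozen}, $\int|\lambda-z|^{-2}\dd\nu_x\to\int|\lambda-z|^{-2}\dd\nu_x^0$ for all non-real $z$. So $\nu_x\to\nu_x^0$ vaguely, and $\nu_x(I)\to\nu_x^0(I)$ for all bounded intervals $I$.

Let $\psi$ be a cutoff with regular support, and choose $\Lambda$ with $V_\hbar\ge1-\Lambda$ on that support. Then \eqref{eq:grad} with $f=\ind_{(-\infty,-\Lambda]}$ gives $\int\psi^2\nu_x((-\infty,-\Lambda])\dd x\le C\hbar^2$. By \eqref{eq:EL} and domination by $C\w^{3/2}$, we conclude that
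\[
\rH\to\vr:=\frac q{6\pi^2}V_-^{3/2}\qquad\text{in }L^1_{\rm loc}.
\]
As $\rH$ is bounded in $L^1\cap L^{5/3}$, it follows that $V=U+\vr*|x|^{-1}-\mu$.

Clearly $\int\vr\le M$. For a trap, equality holds by \eqref{eq:LT}. For a molecule with $\mu<0$, eventually $\Tr\gH=N$ and $V_\hbar\ge|\mu|/2$ outside a fixed ball. Applying \eqref{eq:IMS} to the eigenfunctions of $\gH$, with $\psi$ equal to $1$ near infinity, shows that $\rH$ has mass $O(\hbar^2)$ outside a larger ball. So again $\int\vr=M$.

We have verified the Euler--Lagrange conditions of the strictly convex problem \eqref{eq:TF}, hence $\vr=\rTF$ and $V_-=\kF^2$. Since $\rTF\ne0$, this determines $\mu$, and the whole family converges.
\end{proof}

\subsection{Energy estimates}

\begin{lem}\label{lem:energy}
We have $E_N\le\scE(\gH)\le E_N+C\hbar^{-1}$. Moreover, every state with $\scX(\Gamma)\le\hbar^{-3}$ satisfies
\[
\Tr(|H|\cN)\le\scX(\Gamma)+C\hbar^{-1}.
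\]
\end{lem}

\begin{proof}
By Lieb's variational principle \cite{Lieb}, for every $0\le\gamma\le1$ with trace $N$, some Slater determinant has energy at most the Hartree--Fock energy of $\gamma$. The latter is at most $\scE(\gamma)$. This gives $E_N\le\scE(\gH)$ if $\Tr\gH=N$. Otherwise $U\le0$, and we use $(1-\eps)\gH+\gamma'$, where $0\le\gamma'\le\eps$ carries the missing trace. We dilate $\gamma'$ so that its kinetic and Coulomb energies tend to $0$, and then let $\eps\to0$.

Now let $\scX(\Gamma)\le\hbar^{-3}$. The repulsion is non-negative, so \eqref{eq:LT} applies to $\gamma$ and $\int\vr_\gamma^{4/3}\le C$. The Lieb--Oxford inequality \cite{LO} states that the expectation of $\sum_{i<j}|x_i-x_j|^{-1}$ in a state with particle density $n$ is at least $D(n)-1.68\int n^{4/3}$. With $n=\hbar^{-3}\vr_\gamma$, it gives
\[
\Tr(\cH_N\Gamma)\ge\scE(\gamma)-C\hbar^{-1}.
\]
Since $\mu_\hbar(N-\Tr\gH)=0$, expanding the quadratic term yields
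\begin{equation}\label{eq:expand}
\scE(\gamma)-\scE(\gH)=\Tr\big(H(\gamma-\gH)\big)+\hbar^{-3}D(\vr_\gamma-\rH).
\end{equation}
The last term is non-negative. By \eqref{eq:EL}, $H\gH=HP$, so the first term equals $\Tr(H_+\gamma)+\Tr(H_-(1-\gamma))=\Tr(|H|\cN)$. Therefore
\[
\Tr(|H|\cN)+\big(\scE(\gH)-E_N\big)\le\scX(\Gamma)+C\hbar^{-1}.
\]
Both terms on the left are non-negative, and $\scX(\Gamma)$ can be taken arbitrarily small. This proves the remaining claims.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:comm}}

By Lemma~\ref{lem:energy}, Condition~\eqref{eq:T} holds with
\[
T=C\hbar+\big(\hbar^3\scX(\Gamma)\big)^{1/2}.
\]
Under \eqref{eq:window} we have $T=o(\hbar\lh)$, and $T=O(\hbar)$ if $\scX(\Gamma)=O(\hbar^{-1})$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:hartree} and Theorem~\ref{thm:stab},
\[
S_\Omega(\Gamma)=\Tr s(QPQ)+o(\hbar^{-2}\lh).
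\]
Proposition~\ref{prop:widom} applies with $f=s$ and $V_-=\kF^2$, with a factor $q$ for the spin. Since
\[
\int_0^1\frac{s(t)}{t(1-t)}\dd t=2\int_0^1\frac{-\ln t}{1-t}\dd t=\frac{\pi^2}3,
\]
the limit is $\frac q{24\pi}\int_{\partial\Omega}\kF^2\dd\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
Let $\phi$ be a bounded function with compact support, and let $\chi\in C_c^\infty$ be real and equal to $1$ on that support. By \eqref{eq:Nid}, $(\gamma-P)^2\le\cN$. Hence Lemma~\ref{lem:exc} gives
\[
\|[\phi,\gamma]-[\phi,P]\|_p\le2\|\phi\|_{L^\infty}\|\cN^{1/2}\chi\|_p\le C(\hbar^{-3}T)^{1/p}.
\]
The first claim follows from Proposition~\ref{prop:smooth}(i), which extends to $p>2$ because $[\phi,P]$ is bounded. For the second, we take $\phi=\ind_\Omega$. We have $\|[Q,P]\|_p^p=2\Tr f(QPQ)$ with $f(t)=(t(1-t))^{p/2}$, and we apply Proposition~\ref{prop:widom}.
\end{proof}

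\subsection{Optimality of the energy window}

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
Let $T=L\hbar\lh$ with $L\ge1$ fixed. The constants $c$ and $C$ below do not depend on $L$, provided that $\hbar$ is small in terms of $L$. Let $\Pi=\ind_{|H|\le T}$, and let $d$ be its rank.

We have $V_\hbar\ge2$ outside a fixed ball. On a larger ball, $\vr_\Pi\le CT$ by Lemma~\ref{lem:LEE}. Outside this larger ball, $\vr_\Pi\le C$ by Lemma~\ref{lem:point}, and $\vr_\Pi$ has mass at most $C\hbar^2T$ by \eqref{eq:IMS}. With the Hardy--Littlewood--Sobolev inequality, we get
\[
d\le C\hbar^{-3}T,\qquad D(\vr_\Pi)\le C\|\vr_\Pi\|_{L^{6/5}}^2\le CT^2 .
\]
Let $n=N-\Tr\ind_{H<-T}$. By \eqref{eq:EL},
\[
n\ge\Tr\ind_{-T\le H<0},\qquad d-n\ge\Tr\ind_{0<H\le T}.
\]
Both $\Omega$ and the interior of $\Omega^c$ meet the open set $\{\kF>0\}$. So \eqref{eq:LDOS} with $\eta=T$ and Fatou's lemma show that $n$, $d-n$, $\Tr(Q\Pi)$ and $\Tr(Q^\perp\Pi)$ are all at least $c\hbar^{-3}T$.

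Let $P_1\le\Pi$ be a uniformly distributed random projection of rank $n$. Let $\Gamma$ be the $N$-particle Slater determinant associated with $P'=\ind_{H<-T}+P_1$. Since $-\Pi\le P'-\gH\le\Pi$, we have $|\vr_{P'}-\rH|\le\vr_\Pi$. By \eqref{eq:expand} and Lemma~\ref{lem:energy}, every such state satisfies
\[
\scX(\Gamma)\le\scE(P')-E_N\le C\hbar^{-1}+2Td+\hbar^{-3}D(\vr_\Pi)\le CL^2\hbar^{-1}\lh^2 .
\]
On the other hand, $s(t)\ge t(1-t)$ gives $S_\Omega(\Gamma)\ge\|Q^\perp P'Q\|_2^2$. Let $X=P_1-(n/d)\Pi$, which has mean zero. By unitary invariance, $\mathbb E(X\otimes X)$ is a linear combination of the identity and the flip operator on the tensor square of the range of $\Pi$. The coefficients are fixed by $\Tr X=0$ and $\Tr X^2=n(d-n)/d$. Thus
\[
\mathbb E\,S_\Omega(\Gamma)\ge\mathbb E\|Q^\perp XQ\|_2^2=\frac{n(d-n)}{d(d^2-1)}\Big(\Tr(Q\Pi)\Tr(Q^\perp\Pi)-\frac1d\Tr(Q\Pi Q^\perp\Pi)\Big).
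\]
The last term in the bracket is at most $1$, so the right-hand side is at least $c\hbar^{-3}T=cL\hbar^{-2}\lh$. It remains to take $L\ge A/c$.
\end{proof}

\end{document}
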